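\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\SN}{\mathbb S_N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bsh}{\beta_{\mathrm{sh}}}
\newcommand{\Tsh}{T_{\mathrm{sh}}}
\newcommand{\Ts}{T_{\mathrm s}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
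\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Zh}{\widehat Z}
\newcommand{\Sh}{\operatorname{Sh}}

\title[Half-shattering at the dynamical temperature]
{Half-Shattering at the Dynamical Temperature in the Spherical Pure \(p\)-Spin Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G15, 60K35, 82B44, 82C44, 82D30}
\keywords{spherical spin glass, shattering, dynamical transition, critical window, Kac--Rice formula, Langevin dynamics}

\begin{document}

\begin{abstract}
We determine the critical window in which the Gibbs measure of the spherical pure \(p\)-spin model passes into metastable states, for every \(p\geq3\). At inverse temperature \(\beta_{\mathrm{sh}}+aN^{-1/2}\), the Gibbs mass of the states centered at local minima converges in probability to \(\Phi\bigl(\sqrt2\,(\tfrac{p-2}{p-1})^{(p-1)/2}a\bigr)\), where \(\Phi\) is the normal distribution function. At the dynamical temperature itself, the limit is exactly \(1/2\). This half splits into exponentially many disjoint pure states, each surrounded by a free-energy barrier of order at least \(N^{3/8}\). Equilibrium Langevin dynamics at the transition therefore stays correlated for a stretched-exponential time. A single asymptotically Gaussian variable decides to which half a Gibbs sample belongs, as the random-field theory of the transition predicts. The proof combines a sum-of-squares form of the Kac--Rice exponent, Morse theory on a spherical cap, and fractional moments.
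\end{abstract}

\maketitle

\section{Introduction}

Mean-field theory places the onset of glassy behavior at a dynamical temperature \(\Tsh\), strictly above the static transition temperature \(\Ts\) \cite{KT87,CHS93}. The free energy is analytic at \(\Tsh\). What is predicted to change is the geometry of the Gibbs measure, which should break into exponentially many metastable states. For the spherical pure \(p\)-spin model, these states are bands around local minima, whose complexity was computed in \cite{ABC13} and whose role at low temperature was established in \cite{Subag17}. Ben Arous and Jagannath \cite{BAJ24} proved shattering at the level of the free energy for \(p\geq4\) and \(T\) near \(\Ts\). They conjectured that it persists up to and including \(\Tsh\), and they asked whether the bands carry Gibbs mass tending to one, or at least of order one \cite[Section~2.5]{BAJ24}. El Alaoui, Montanari, and Sellke \cite{EMS25} proved shattering of the Gibbs measure for large \(p\), on an interval that stays away from \(\Tsh\).

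The endpoint is delicate. Kim \cite{Kim26} showed that the definition of \cite{BAJ24} fails at \(T=\Tsh\) for \(p=3\), and obtained partial results for \(p\geq4\). In that work the marked Kac--Rice exponent touches the full free energy at one overlap, and for \(p=3\) the contact is of fourth order. Estimates on the exponential scale thus leave open how much of the Gibbs measure lies in metastable states at the transition.

We answer this question for every \(p\geq3\): one half. We also find the width and the profile of the transition, and we show that the metastable half traps the dynamics for a stretched-exponential time. The underlying picture comes from physics. Sarlat, Billoire, Biroli, and Bouchaud \cite{SBBB09} argued that finite-size scaling at this transition is governed by fluctuations of the critical temperature of order \(N^{-1/2}\). Franz, Parisi, Ricci-Tersenghi, and Rizzo \cite{FPRR11} derived from replica field theory that the transition is a spinodal in a Gaussian random field, which varies from state to state, with overlap fluctuations of order \(N^{-1/4}\). We know of no earlier proof of this picture in a spin glass model.

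Fix \(p\geq3\). On \(\SN=S^{N-1}(\sqrt N)\), with overlap \(R(x,y)=x\cdot y/N\) and uniform probability measure \(\mu_N\), let
\[
 H_N(x)=N^{-(p-1)/2}\langle\mathbf J,x^{\otimes p}\rangle,
 \qquad
 Z_{N,\beta}(A)=\int_Ae^{-\beta H_N}\dd\mu_N,
\]
where \(\mathbf J\) has independent standard Gaussian entries. Write \(Z_{N,\beta}=Z_{N,\beta}(\SN)\), and let \(G_{N,\beta}=Z_{N,\beta}(\cdot)/Z_{N,\beta}\) be the Gibbs measure. Set
\[
 \bsh^2=\Tsh^{-2}=\frac{(p-1)^{p-1}}{p(p-2)^{p-2}},
 \quad s_*=\frac{p-2}{p-1},
 \quad q_*=\sqrt{s_*},
 \quad u_\infty=2\sqrt{\frac{p-1}p}.
\]
Here \(-u_\infty\) is the threshold energy and \(q_*\) is the contact overlap of \cite{Kim26}. Throughout the paper,
\begin{equation}\label{eq:window}
 \beta=\bsh+\frac a{\sqrt N},\qquad a\in\R\text{ fixed}.
\end{equation}
The part of the sphere attached to local minima is
\[
 \cU_N(q)=\bigcup_{x\text{ local minimum of }H_N}\{\sigma\in\SN:R(x,\sigma)\geq q\}.
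\]
To describe it we use two auxiliary overlaps \(q_*<q_N^-<q_N^+\), defined by
\begin{equation}\label{eq:qpm}
 \begin{gathered}
 D(t)=(p-1)(t^2-s_*),\\
 D(q_N^-)=d_N=N^{-3/10},\qquad D(q_N^+)=\eta_N=N^{-2/9}.
 \end{gathered}
\end{equation}
They lie on the two sides of the critical scale \(N^{-1/4}\). The cap around \(\sigma\) and its rescaled ground-state energy are
\[
 \begin{gathered}
 C_N(\sigma)=\{x\in\SN:R(x,\sigma)\geq q_N^-\},\\
 W_N(\sigma)=\sqrt N\Bigl(\max_{x\in C_N(\sigma)}\frac{-H_N(x)}N-u_\infty\Bigr).
 \end{gathered}
\]

\begin{theorem}[Main theorem]\label{thm:main}
Let \(p\geq3\), and let \(\beta\) be as in \eqref{eq:window}. For every deterministic sequence \(q_N=q_*+o(N^{-1/4})\),
\begin{equation}\label{eq:main}
 G_{N,\beta}\bigl(\cU_N(q_N)\bigr)\xrightarrow{\Pp}
 m_p(a):=\Phi\bigl(\sqrt2\,s_*^{(p-1)/2}a\bigr),
\end{equation}
where \(\Phi\) is the standard normal distribution function. In particular, the limit at \(T=\Tsh\) is \(1/2\).

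Moreover, let \(\sigma\) be sampled from \(G_{N,\beta}\). Under the joint law of \((H_N,\sigma)\), the variable \(W_N=W_N(\sigma)\) converges in distribution to a Gaussian with mean \(as_*^{p/2}\) and variance \(s_*/2\), and the following holds with probability tending to one.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.2em]
 \item If \(W_N<0\), then \(C_N(\sigma)\) contains no critical point of \(H_N\).
 \item If \(W_N>0\), then \(C_N(\sigma)\) contains exactly one critical point \(x\). It is a local minimum, and
 \[
  -\frac{H_N(x)}N=u_\infty+\frac{W_N}{\sqrt N},
  \qquad
  R(x,\sigma)^2=s_*+\frac{1+o(1)}{(p-1)N^{1/4}}\sqrt{\frac{8W_N}{u_\infty}}.
 \]
\end{enumerate}
\end{theorem}

The mass in \eqref{eq:main} is shattered. Let
\[
 B_N(x)=\{\sigma:q_N^-\leq R(x,\sigma)\leq q_N^+\},
 \qquad
 \Sigma_*=\frac12\log(p-1)-\frac{p-2}p>0.
\]

\begin{theorem}[Structure of the metastable part]\label{thm:states}
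In the setting of Theorem~\ref{thm:main}, for every \(\eps>0\) there are \(\kappa,c>0\) for which the following holds with probability tending to one. There are a set \(X_N\) of local minima and pairwise disjoint Borel sets \(K(x)\subseteq B_N(x)\), \(x\in X_N\), such that
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.2em]
 \item \(\sum_{x\in X_N}G_{N,\beta}(K(x))\geq m_p(a)-\eps\);
 \item \(N^{-1}\log G_{N,\beta}(K(x))=-\Sigma_*+o(1)\), uniformly in \(x\in X_N\);
 \item each \(K(x)\) is a pure state: two independent samples from \(G_{N,\beta}(\cdot\mid K(x))\) have overlap within \(N^{-1/15}\) of \(s_*\), except with probability at most \(e^{-cN^{4/5}}\);
 \item each \(K(x)\) is surrounded by a barrier: the shell
 \[
  \Sh(x)=\{\sigma:\kappa N^{-1/8}\leq q_*-R(x,\sigma)\leq2\kappa N^{-1/8}\}
 \]
 satisfies \(G_{N,\beta}(\Sh(x))\leq e^{-cN^{3/8}}G_{N,\beta}(K(x))\).
\end{enumerate}
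\end{theorem}

A cubic potential at a spinodal would produce barriers of height \(N(N^{-1/4})^3=N^{1/4}\). Part (4) shows that the barriers of the pure model are higher by a power of \(N\).

Let \((P_\tau)\) be the Langevin semigroup on \(\SN\), with generator \(\Delta-\beta\nabla H_N\cdot\nabla\). Let \(\Gamma_N(\tau)=\E R(\sigma_0,\sigma_\tau)\) be the correlation function of the dynamics started from \(G_{N,\beta}\), averaged over the disorder.

\begin{corollary}\label{cor:dynamics}
Let \(p\geq3\), let \(\beta\) be as in \eqref{eq:window}, and let \(\tau_N\geq0\) be deterministic.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.2em]
 \item If \(\tau_N\leq\exp(o(N^{3/8}))\), then \(\liminf_N\Gamma_N(\tau_N)\geq s_*m_p(a)\). At \(T=\Tsh\), this lower bound is \(s_*/2\).
 \item If \(\tau_N\leq\exp(o(N^{1/4}))\) and \(\beta'=\bsh+a'N^{-1/2}\) with \(a'\) fixed, then
 \[
  \lVert G_{N,\beta'}P_{\tau_N}-G_{N,\beta}\rVert_{\mathrm{TV}}
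  \geq|m_p(a)-m_p(a')|-o_{\Pp}(1).
 \]
\end{enumerate}
\end{corollary}

By part (2), a change of temperature of order \(N^{-1/2}\) inside the window takes an equilibrated system out of equilibrium for a stretched-exponential time.

We now outline the proof. We first pass to the planted model, in which the Gibbs sample \(\sigma\) is a spike in the disorder, as in \cite{EMS25}. The Kac--Rice exponent of the spiked landscape was computed in \cite{BMMN19}; see also \cite{RBBC19}. Up to a constant, it is the marked exponent of \cite{Kim26}. We rewrite its negative as a square plus a term that is nonnegative for overlaps above \(q_*\). This shows that all critical points in \(C_N(\sigma)\) are minima.

A first-moment bound cannot show that a minimum exists. For this we use that \(q_*\) is also the overlap at which the restriction of \(H_N\) to a latitude around \(\sigma\) becomes topologically trivial, in the sense of \cite{Fyodorov15,BCNS22}. The boundary of the cap thus carries a single local minimum. By Morse theory, the sign of the normal derivative there decides whether the interior contains one critical point or none. That derivative is asymptotically Gaussian.

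For the barrier, we bound the moment of order \(1/2\) of the partition function of a latitude. This is a finite-\(N\) form of the one-step replica-symmetry-breaking bound \cite{Guerra03,Talagrand06}. At the exponent \(1/2\), the terms of order three and four in the distance to \(q_*\) cancel, and the term of order five gives \(N^{3/8}\).

Section~\ref{sec:model} introduces the planted model, and Section~\ref{sec:KR} proves the Kac--Rice bound. Section~\ref{sec:Morse} contains the topological argument and Section~\ref{sec:barrier} the fractional-moment estimates. The main results are proved in Section~\ref{sec:proofs}. Section~\ref{sec:discussion} compares them with \cite{BAJ24,Kim26} and states what remains open.

\section{Model, Gibbs measure, and planting}\label{sec:model}

Constants \(c,C>0\) depend only on \(p\) and \(a\), unless otherwise indicated, and inequalities are asserted for large \(N\). A quantity is \emph{negligible} if it is \(O(\exp(-N^c))\) for some \(c>0\). We often drop the indices of \(H_N\), \(Z_{N,\beta}\), \(G_{N,\beta}\), and \(W_N\). Latitudes are denoted by \(L(x,t)=\{y\in\SN:R(x,y)=t\}\). The overlap of a uniform point with a fixed point has density \(\nu_N(t)=c_N(1-t^2)^{(N-3)/2}\), where \(c_N\) is of order \(\sqrt N\). We repeatedly use that
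\begin{equation}\label{eq:fsh}
 f_{\mathrm{sh}}(s)=\bsh^2ps^{p-2}(1-s)
\end{equation}
has a unique and nondegenerate maximum on \([0,1]\), attained at \(s_*\) and equal to one.

The planted law is
\[
 \Q(\dd H,\dd\sigma)=e^{-\beta H(\sigma)-N\beta^2/2}\,\Pp(\dd H)\,\mu_N(\dd\sigma).
\]
Under \(\Q\), the point \(\sigma\) is uniform and
\begin{equation}\label{eq:planted}
 H=\widetilde H-\beta NR(\cdot,\sigma)^p,
\end{equation}
where \(\widetilde H\) has law \(\Pp\) and is independent of \(\sigma\). The conditional law of \(\sigma\) given \(H\) is \(G\). The law of \(H\) has density \(\Zh=Ze^{-N\beta^2/2}\) with respect to \(\Pp\), so
\begin{equation}\label{eq:sizebias}
 \Q(\Zh\leq y)\leq y\qquad(y>0).
\end{equation}
Let \(\cG\) be the event that \(|H|/N\), the norm of the Euclidean gradient divided by \(\sqrt N\), and the operator norm of the Euclidean Hessian are at most \(C_0\) on the ball of radius \(\sqrt N\). For large \(C_0\), its complement has probability at most \(e^{-cN}\) under \(\Pp\) \cite[Proposition~2.7]{EMS25}, and by \eqref{eq:planted} also under \(\Q\).

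We write \(\langle\cdot\rangle\) for the average over independent samples \(\sigma^1,\sigma^2\) from \(G\), and \(R_{12}=R(\sigma^1,\sigma^2)\).

\begin{lemma}\label{lem:overlap}
We have \(N\,\E_\Q\langle|R_{12}|^p\rangle\to0\).
\end{lemma}

\begin{proof}
Under \(\Q\), we may replace \(\sigma^2\) by the planted point \(\sigma\). For \(A\subseteq[-1,1]\), let \(\Zh(A)\) be the contribution to \(\Zh\) of the points whose overlap with \(\sigma\) lies in \(A\). By \eqref{eq:planted},
\[
 \E_\Q\Zh(A)=\int_A\nu_N(r)e^{N\beta^2r^p}\dd r.
\]
Since \(p\geq3\), this is at most \(\exp(-cN^{1/5})\) for \(A=\{N^{-2/5}\leq|r|\leq r_0\}\), if \(r_0\) is small.

Now fix \(r\) with \(r_0\leq|r|<1\). On \(L(\sigma,r)\), the field \(\widetilde H-\widetilde H(r\sigma)\) is a mixed spherical model with covariance function \(\varphi(y)=(r^2+(1-r^2)y)^p-r^{2p}\). By the Crisanti--Sommers formula \cite{Talagrand06,Chen13}, its limiting free energy at \(\bsh\) is at most
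\[
 \frac{\bsh^2}2\bigl(\varphi(1)-\varphi(y)\bigr)+\frac y{2(1-y)}+\frac12\log(1-y)
\]
for every \(y\in[0,1)\); see \cite[Lemma~3.1]{EMS25}. Take \(y=|r|/(1+|r|)\), and add the spike \(\bsh^2r^p\) and the entropy \(\frac12\log(1-r^2)\). The contribution of this latitude to \(\Zh\) then has exponential rate at most
\[
 \frac12\bigl(\bsh^2|r|^p+|r|+\log(1-|r|)\bigr)
 =\frac12\int_0^{|r|}\frac{v\,(f_{\mathrm{sh}}(v)-1)}{1-v}\dd v<0.
\]
By Gaussian concentration, the probability of exceeding this rate by a fixed amount is exponentially small. On \(\cG\), the free energy of \(L(\sigma,r)\) is Lipschitz in \(r\) away from \(\pm1\), and small fixed neighborhoods of \(\pm1\) contribute at most \(e^{-N}\) because of their volume. A finite net therefore gives \(\Zh(\{|r|\geq r_0\})\leq e^{-cN}\) with probability at least \(1-e^{-cN}\).

By \eqref{eq:sizebias} with \(y=\exp(-N^{1/10})\), the expected Gibbs mass of \(\{|R(\cdot,\sigma)|\geq N^{-2/5}\}\) is negligible. Since \(N^{1-2p/5}\to0\), the lemma follows.
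\end{proof}

We use Pisier's inequality \cite[Theorem~2.2]{Pisier86}: a locally Lipschitz integrable function \(Y\) of \(\mathbf J\) satisfies
\begin{equation}\label{eq:Pisier}
 \E|Y-\E Y|\leq\sqrt{\pi/2}\;\E\lVert\nabla_{\mathbf J}Y\rVert.
\end{equation}
Its first consequence is known for fixed \(\beta<\Ts^{-1}\) \cite{JLM20}.

\begin{corollary}\label{cor:TV}
We have \(\E|\Zh-1|\to0\). Hence \(\Q\) and \(\Pp(\dd H)\,G(\dd\sigma)\) are at total variation distance \(o(1)\).
\end{corollary}

\begin{proof}
We have \(\lVert\nabla_{\mathbf J}\Zh\rVert=\beta\Zh\,(N\langle R_{12}^p\rangle)^{1/2}\). Its expectation is at most \(\beta(N\E_\Q\langle|R_{12}|^p\rangle)^{1/2}\). Apply \eqref{eq:Pisier} and Lemma~\ref{lem:overlap}.
\end{proof}

\section{A planted Kac--Rice upper bound}\label{sec:KR}

For \(w>0\) and \(z\in\R\), define
\[
 \begin{gathered}
 j_w(z)=\frac12\Bigl(\frac{wz^2}{1+w}-\log w-1\Bigr),
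 \qquad z_w=\sqrt w+\frac1{\sqrt w},\\
 \Omega(z)=\min_{0<\zeta\leq1}j_\zeta(z),
 \qquad I_w(z)=j_w(z)-\Omega(z).
 \end{gathered}
\]
The function \(\Omega\) is the logarithmic potential of the semicircle law, but we need only this formula. The choice \(\zeta=(1+z^2)^{-1}\) gives \(\Omega(z)\leq\frac12\log(1+z^2)\). Clearly \(I_w\geq0\) for \(w\leq1\). Differentiating \(j_v\) in \(v\) gives, for every \(w>0\) and \(\zeta\in(0,1]\),
\begin{equation}\label{eq:Ilower}
 I_w(z)\geq\frac12\int_w^\zeta\Bigl(1-\frac{z^2}{z_v^2}\Bigr)\frac{\dd v}v,
 \qquad z_v^2=4+\frac{(1-v)^2}v.
\end{equation}

Let \(A_k\) be a \(k\times k\) GOE matrix with variance \(1/N\) off the diagonal and \(2/N\) on it. The following estimates are proved in Appendix~\ref{app:GOE}.

\begin{lemma}[GOE estimates]\label{lem:GOE}
Let \(k\in\{N-2,N-1\}\).
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
 \item For \(z\in\R\) and bounded \(\vartheta\), \(\E\det(A_k+z-\vartheta e_1e_1^{\mathsf T})^2\leq N^Ce^{2N\Omega(z)}\).
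 \item For \(0\leq\vartheta\leq1\) and \(0<\delta\leq1\),
 \[
  \Pp\bigl(\lambda_{\min}(A_k-\vartheta e_1e_1^{\mathsf T})\leq-2-\delta\bigr)\leq CN^{1/4}e^{-cN\delta^{3/2}}.
 \]
 \item For \(N^{-2/3}\leq\delta\leq2\), \(\Pp(\lambda_{\min}(A_k)\geq-2+\delta)\leq Ce^{-cN^2\delta^3}\).
\end{enumerate}
\end{lemma}

Work under \(\Q\), conditionally on \(\sigma\). Fix \(x\) with \(R(x,\sigma)=t\in[1/2,1)\), and put
\[
 s=t^2,\qquad w=(p-1)(1-s)=1-D(t),\qquad f=\beta^2ps^{p-2}(1-s).
\]
Choose an orthonormal tangent frame \(e_1,\dots,e_{N-1}\) at \(x\) with \(\sigma=tx+\sqrt{N(1-s)}\,e_1\), and set
\[
 u=-\frac{H(x)}N,\qquad z=\frac{2u}{u_\infty},\qquad\gamma=-\frac{\partial_1H(x)}{\sqrt N}.
\]
By \cite[Lemma~3.2]{ABC13} and \eqref{eq:planted}, the following are independent:
\begin{equation}\label{eq:jet}
 \begin{gathered}
 u\sim\mathcal N(\beta t^p,1/N),\qquad
 \gamma\sim\mathcal N(\beta pt^{p-1}\sqrt{1-s},\,p/N),\\
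 (\partial_iH(x))_{2\leq i\leq N-1}\sim\mathcal N(0,p\,\mathrm{Id}),\\
 (\partial^{\mathrm{amb}}_{ij}H(x))_{i,j\leq N-1}\stackrel d=
 \sqrt{p(p-1)}\,\bigl(A_{N-1}-\sqrt{fw}\,e_1e_1^{\mathsf T}\bigr).
 \end{gathered}
\end{equation}
Here \(\partial^{\mathrm{amb}}\) denotes Euclidean derivatives. By homogeneity, the spherical Hessian is
\begin{equation}\label{eq:Hess}
 \sqrt{p(p-1)}\,\bigl(A_{N-1}+z-\sqrt{fw}\,e_1e_1^{\mathsf T}\bigr).
\end{equation}
Let \(\Q_{u,t}\) be the law obtained by conditioning also on \(H(x)=-Nu\) and \(\nabla H(x)=0\). A \emph{property} is a Borel set of triples \((H,\sigma,x)\) that is invariant under simultaneous rotations.

\begin{proposition}[Planted Kac--Rice bound]\label{prop:KR}
For every property \(\cP\), the \(\Q\)-expected number of critical points \(x\) with \(R(x,\sigma)\geq1/2\) that have \(\cP\) is at most
\[
 N^C\sup_{u\in\R,\ 1/2\leq t<1}e^{(N-3)\Psi(u,t)}\,\Q_{u,t}(\cP)^{1/2},
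\]
where
\begin{equation}\label{eq:SOS}
 \Psi(u,t)=-I_w(z)-\frac{(p-1)s}{2p(1+w)}\bigl(z-z_w\sqrt f\,\bigr)^2.
\end{equation}
In particular, \(\Psi(u,t)\leq0\) for \(t\geq q_*\).
\end{proposition}

\begin{proof}
Almost surely \(\sigma\) itself is not critical. We apply the marked Kac--Rice formula \cite[Theorem~6.4]{AW09}, which extends to Borel marks because \(H\) ranges over a finite-dimensional space. The Cauchy--Schwarz inequality and Lemma~\ref{lem:GOE}(a) separate the determinant from the mark. The volume of \(\SN\) is \(N^{O(1)}(2\pi e)^{N/2}\). By \eqref{eq:jet}, the expected number is therefore at most
\[
 N^C\int_{1/2}^1\int_\R(1-s)^{-3/2}e^{N\Psi(u,t)}\,\Q_{u,t}(\cP)^{1/2}\dd u\dd t,
\]
where
\begin{equation}\label{eq:Psiraw}
 \Psi=\tfrac12+\tfrac12\log w+\Omega(z)-\tfrac12(u-\beta t^p)^2-\tfrac12fs.
\end{equation}
The function \((1-s)^{-3/2}e^{3\Psi}\) has bounded integral, which gives the stated supremum.

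To obtain \eqref{eq:SOS}, put \(\alpha=(p-1)s/p\) and \(y=\sqrt{f/w}\). Then
\[
 u^2=\frac{\alpha+w}{1+w}z^2,\qquad
 \beta t^pu=\alpha yz,\qquad
 \beta^2s^p+fs=\alpha(1+w)y^2.
\]
Consequently,
\[
 (u-\beta t^p)^2+fs=\frac{wz^2}{1+w}+\frac\alpha{1+w}\bigl(z-(1+w)y\bigr)^2.
\]
Substitute this in \eqref{eq:Psiraw} and use \((1+w)y=z_w\sqrt f\).
\end{proof}

\begin{lemma}[The exponent near the contact point]\label{lem:exponent}
Write \(D=D(t)\), and fix \(\eps\in(0,1/2]\) and \(\delta>0\).
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
 \item If \(d_N\leq D\leq\eta_N\) and \(|z^2-4-D^2|\geq\eps D^2\), then \(I_w(z)\geq c\eps^2D^3\).
 \item If \(D\geq\eta_N\), then \(\Psi\leq-cD^4\).
 \item If \(0\leq D\leq2d_N\) and \(z^2\geq4+\delta N^{-1/2}\), then \(I_w(z)\geq c\delta^{3/2}N^{-3/4}\).
 \item If \(|D|\leq N^{-1/4}\), then \(\Psi\leq N^{-3/4}+N^{-1/4}(4-z^2)_+\).
\end{enumerate}
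\end{lemma}

\begin{proof}
Each part uses \eqref{eq:Ilower} with a suitable \(\zeta\).

(a) If \(z^2-4\leq(1-\eps)D^2\), take \(\zeta=1-(1-\eps/4)D\). Then \(z_v^2-z^2\geq\eps D^2/2\) on \([w,\zeta]\). If \(z^2-4\geq(1+\eps)D^2\), take \(\zeta=1-(1+\eps/8)D\). Then \(z^2-z_v^2\geq\eps D^2/2\) on \([\zeta,w]\).

(b) Since \(\eta_N^2\gg N^{-1/2}\), \eqref{eq:fsh} gives \(f\leq1-4c_0D^2\) for some \(c_0\in(0,1/4]\). If \(|z|\geq(1-c_0D^2)z_w\), then \(|z-z_w\sqrt f|\geq2c_0D^2\), and the square in \eqref{eq:SOS} suffices. Otherwise take \(\zeta=(1+c_0D^2)w\leq1\). On \([w,\zeta]\) we have \(z_w^2/z_v^2\leq v/w\), hence \(z^2/z_v^2\leq1-c_0D^2\). Thus \(I_w(z)\geq cD^4\).

(c) Take \(\zeta=1-\frac12\sqrt\delta N^{-1/4}\). The interval \([\zeta,w]\) has length at least \(\frac14\sqrt\delta N^{-1/4}\), and \(z^2-z_v^2\geq\frac12\delta N^{-1/2}\) on it.

(d) Only \(w>1\) needs proof. Take \(\zeta=1\), and use \(z_v^2-z^2\leq D^2+(4-z^2)_+\) on \([1,w]\).
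\end{proof}

\begin{corollary}[Critical points in the cap]\label{cor:interior}
The \(\Q\)-expected number of critical points in \(C_N(\sigma)\) is at most \(N^C\). For fixed \(\eps\in(0,1/2]\), outside an event of negligible probability, each of them is a nondegenerate local minimum and satisfies
\begin{equation}\label{eq:location}
 t\leq q_N^+,\qquad z>0,\qquad|z^2-4-D(t)^2|\leq\eps D(t)^2.
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:KR}. The first claim follows from \(\Psi\leq0\). Since \(N\eta_N^4=N^{1/9}\) and \(Nd_N^3=N^{1/10}\), parts (b) and (a) of Lemma~\ref{lem:exponent} give the first and third conditions in \eqref{eq:location}. The square in \eqref{eq:SOS} gives the second. These conditions imply \(z\geq2+d_N^2/10\). Finally, for \(t\geq q_N^-\),
\begin{equation}\label{eq:subcritical}
 fw\leq(\beta/\bsh)^2w\leq(1+CN^{-1/2})(1-d_N)\leq1.
\end{equation}
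By Lemma~\ref{lem:GOE}(b), the matrix \eqref{eq:Hess} is thus positive definite outside an event of negligible \(\Q_{u,t}\)-probability.
\end{proof}

\section{A topological dichotomy in the cap}\label{sec:Morse}

We use the following consequence of Morse theory \cite{Braess74,Laudenbach11}. Let \(M\) be a compact connected manifold, possibly with boundary. Let \(H\) be a Morse function on \(M\) with no critical point on \(\partial M\), whose restriction to \(\partial M\) is also Morse. Then \(M\) has the homotopy type of a cell complex with one \(k\)-cell for each interior critical point of index \(k\), and one for each critical point of \(H|_{\partial M}\) of index \(k\) at which \(H\) increases in the inward direction. If \(n_k\) is the number of \(k\)-cells, connectedness gives
\begin{equation}\label{eq:Morse}
 1\leq n_0\leq1+n_1.
\end{equation}
For a fixed latitude or cap around \(\sigma\), the hypotheses hold almost surely, because the Gaussian variables in \eqref{eq:jet} are nondegenerate \cite[Chapter~6]{AW09}.

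Let \(t\in[q_N^-,q_N^+]\) and \(x\in L(\sigma,t)\). This latitude is a sphere of squared radius \(N(1-s)\), with radial vector
\[
 x-t\sigma=(1-s)x-t\sqrt{N(1-s)}\,e_1
\]
and tangent frame \(e_2,\dots,e_{N-1}\). By \eqref{eq:jet} and homogeneity, the Hessian of \(H|_{L(\sigma,t)}\) at \(x\) is \(\sqrt{p(p-1)}\,(A_{N-2}+\lambda)\), where \(\lambda=\lambda(x)\) is defined by
\begin{equation}\label{eq:lambda}
 \frac{t\gamma}{\sqrt{1-s}}=p\Bigl(u-\frac{\lambda u_\infty}2\Bigr).
\end{equation}
From \eqref{eq:jet}, the variable \(\lambda\) is centered, with variance \((1+w)/(Nw)\), and its covariance with \(u\) is \(2/(Nu_\infty)\). Gaussian regression gives
\begin{equation}\label{eq:regression}
 u=\beta t^p+\frac{2w}{u_\infty(1+w)}\lambda+\frac{\varsigma g}{\sqrt N},
 \qquad
 \varsigma^2=1-\frac{pw}{(p-1)(1+w)}.
\end{equation}
Here \(g=g(x)\) is standard Gaussian, and it is independent of the gradient and the Hessian of \(H|_{L(\sigma,t)}\) at \(x\).

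Let \(x_t\) minimize \(H\) on \(L(\sigma,t)\). Write \(u_t=-H(x_t)/N\) and \(W^-=\sqrt N(u_{q_N^-}-u_\infty)\).

\begin{proposition}[Trivial latitudes]\label{prop:latitude}
Uniformly in \(t\in[q_N^-,q_N^+]\), the following fails with negligible \(\Q\)-probability: \(H|_{L(\sigma,t)}\) has no critical point of index one, \(x_t\) is its only local minimum, and \(|\lambda(x_t)-2|\leq D(t)^2\). Moreover, \(W^-\) converges in distribution under \(\Q\) to \(\mathcal N(aq_*^p,s_*/2)\).
\end{proposition}

\begin{proof}
The latitude has volume \(N^{O(1)}(2\pi e(1-s))^{N/2}\). Let \(\mathcal E\) be a condition on \((\lambda,A_{N-2})\). The Kac--Rice formula and Lemma~\ref{lem:GOE}(a) bound the expected number of critical points of \(H|_{L(\sigma,t)}\) satisfying \(\mathcal E\) by
\[
 N^C\int_\R e^{-NI_w(\lambda)}\,\Pp(\mathcal E\mid\lambda)^{1/2}\dd\lambda.
\]
Since \(\int e^{-I_w}\leq C\), Lemma~\ref{lem:exponent}(a) with \(\eps=1/2\) shows that the contribution from outside
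\[
 2+D(t)^2/10\leq|\lambda|\leq2+D(t)^2
\]
is negligible. In this range, by Lemma~\ref{lem:GOE}(b) and symmetry, the Hessian is definite with the sign of \(\lambda\), up to negligible probability. The expected number of critical points of index one is therefore negligible, as is that of local minima with \(|\lambda-2|>D(t)^2\). By \eqref{eq:Morse} on the latitude, the first assertion follows, and the expected number of local minima is \(1+o(1)\).

Let \(A\subseteq\R\) be Borel. By the Kac--Rice formula and the independence of \(g\), the expected number of local minima with \(g(x)\in A\) equals \((1+o(1))\Pp(g\in A)\). This bounds \(\Q(g(x_t)\in A)\) from above. The same bound for the complement of \(A\) shows that \(g(x_t)\) is asymptotically standard Gaussian.

Now take \(t=q_N^-\). Then \(\lambda(x_t)=2+O(d_N^2)\), \(2w/(1+w)=\sqrt w+O(d_N^2)\), and \(\varsigma^2\to s_*/2\). Equation \eqref{eq:regression} becomes
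\[
 u_t=\beta t^p+\sqrt{p(1-t^2)}+\frac{\varsigma g(x_t)}{\sqrt N}+O(d_N^2).
\]
At \(t=q_*\), the function \(\bsh t^p+\sqrt{p(1-t^2)}\) equals \(u_\infty\), and its derivative vanishes because \(f_{\mathrm{sh}}(s_*)=1\). Since \(d_N^2=o(N^{-1/2})\), we obtain \(W^-=aq_*^p+\varsigma g(x_t)+o(1)\) with probability tending to one.
\end{proof}

\begin{proposition}[One critical point or none]\label{prop:dichotomy}
Under \(\Q\), we have \(W-W^-\to0\) in probability, and assertions \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main} hold with probability tending to one.
\end{proposition}

\begin{proof}
We apply \eqref{eq:Morse} to \(M=C_N(\sigma)\). By Corollary~\ref{cor:interior} and Proposition~\ref{prop:latitude}, with probability tending to one, all interior critical points are minima, the restriction to the boundary has no critical point of index one, and its only local minimum is \(x^-=x_{q_N^-}\). Thus \(n_1=0\) and \(n_0=1\).

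By \eqref{eq:lambda}, \(\gamma(x^-)\) has the sign of \(W^-\) whenever \(|W^-|>C\sqrt Nd_N^2=CN^{-1/10}\). This event has probability tending to one. If \(W^-<0\), then \(H\) increases inward at \(x^-\), so \(x^-\) gives the only \(0\)-cell. The interior then has no critical point, and \(W=W^-\). If \(W^->0\), the only \(0\)-cell is interior. The cap then contains exactly one critical point \(x\), which minimizes \(H\) on the cap, and \(W\geq W^->0\).

It remains to compare \(W\) and \(W^-\) in the second case. The function \(t\mapsto u_t\) is Lipschitz on \([q_N^-,q_N^+]\). Move \(x_t\) along the geodesic through \(\sigma\). At each point of differentiability, this gives \(u_t'=\gamma(x_t)/\sqrt{1-t^2}\). By \eqref{eq:lambda},
\[
 \frac{\dd}{\dd t}\,\frac{u_t-u_\infty}{t^p}=\frac{pu_\infty}{2t^{p+1}}\bigl(2-\lambda(x_t)\bigr).
\]
On \(\cG\), the variable \(\lambda\) is bounded. Proposition~\ref{prop:latitude} and Fubini's theorem give
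\[
 \E_\Q\Bigl[\1_\cG\int_{q_N^-}^{q_N^+}|\lambda(x_t)-2|\dd t\Bigr]\leq C\eta_N^3=o(N^{-1/2}).
\]
Since \(R(x,\sigma)\leq q_N^+\) and \(W^-\) is tight, \(W-W^-\to0\) in probability. Finally, \(z^2-4=(1+o(1))8W/(u_\infty\sqrt N)\) at \(x\). Since \(\eps\) in \eqref{eq:location} is arbitrary, this gives the formula for \(R(x,\sigma)^2\).
\end{proof}

\begin{lemma}[Independence of the cutoff]\label{lem:cutoff}
If \(q_N=q_*+o(N^{-1/4})\), then the symmetric difference of \(\{\sigma\in\cU_N(q_N)\}\) and \(\{W>0\}\) has \(\Q\)-probability \(o(1)\).
\end{lemma}

\begin{proof}
The limit law of \(W\) has no atom at zero. On \(\{W>0\}\), Proposition~\ref{prop:dichotomy} therefore gives a local minimum with \(R(x,\sigma)\geq q_N\), up to probability \(o(1)\). On \(\{W<0\}\), it remains to exclude local minima with \(t\in[q_N,q_N^-]\).

For such \(t\), suppose that \(\delta=\min\{2-z,2\}\geq N^{-11/20}\). By \eqref{eq:Hess} and Lemma~\ref{lem:GOE}(c), the \(\Q_{u,t}\)-probability that \(x\) is a local minimum is at most \(Ce^{-cN^2\delta^3}\). Lemma~\ref{lem:exponent}(d) gives \(N\Psi\leq N^{1/4}+4N^{3/4}\delta\), whereas
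\[
 N^2\delta^3\geq N^{9/10}\delta\geq N^{7/20}.
\]
By Proposition~\ref{prop:KR}, outside a negligible event, every local minimum with \(t\in[q_N,q_N^-]\) has \(u\geq u_\infty-o(N^{-1/2})\).

Such a minimum is at distance \(o(N^{1/4})\) from \(L(\sigma,q_N^-)\). Its gradient vanishes, and the Hessian is bounded on \(\cG\). Its existence therefore implies \(W^-\geq-o(1)\). The probability that this holds together with \(W<0\) tends to zero.
\end{proof}

\section{Fractional moments and the barrier}\label{sec:barrier}

Gaussian concentration controls logarithms of partition functions only to order \(\sqrt N\), which exceeds the barrier that we want to prove. We use fractional moments instead. Below, \(\dd\omega\) is the uniform probability measure on a unit sphere.

\begin{lemma}[Fractional moment bound]\label{lem:Kahane}
Let \(k\in\{N-2,N-1\}\), and let \(X\) be a smooth centered Gaussian field on the unit sphere of \(\R^k\) with covariance \(N\varphi(\omega\cdot\omega')\). Suppose that \(\varphi(y)\geq by-b_0\) on \([-1,1]\), where \(b\geq0\) and \(b_0\in\R\). Put \(M=\int e^{X(\omega)-N\varphi(1)/2}\dd\omega\). If \(0<\theta<1\), \(1/2\leq\chi\leq1\), and \(\theta b\chi<1\), then
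\[
 \log\E M^\theta\leq C\log N+\frac{N\theta}2\,\Theta,
\]
where
\begin{equation}\label{eq:Theta}
 \Theta=(1-\theta)b_0-b+\frac1\chi-1+\log\chi-\frac1\theta\log(1-\theta b\chi).
\end{equation}
\end{lemma}

\begin{proof}
Kahane's inequality \cite{Kahane85} states that the expectation of a concave function of the normalized integral \(\int e^{X-\E X^2/2}\) does not decrease when the covariance of \(X\) is decreased pointwise. Let \(h\) be a standard Gaussian vector in \(\R^k\), and let \(M'\) be the normalized integral of \(X'(\omega)=\sqrt{Nb}\,h\cdot\omega\). Add an independent constant Gaussian field of variance \(N|b_0|\) to \(X\) if \(b_0\geq0\), and to \(X'\) otherwise. In either case, Kahane's inequality gives
\[
 \E M^\theta\leq e^{N\theta(1-\theta)b_0/2}\,\E(M')^\theta.
\]
Write \(h\cdot\omega=\lVert h\rVert r\). The variable \(r\) has density at most \(C\sqrt N(1-r^2)^{(k-3)/2}\), and
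\[
 \sqrt{Nb}\,\lVert h\rVert r\leq\frac{b\chi\lVert h\rVert^2}2+\frac{Nr^2}{2\chi},
 \qquad
 \frac{r^2}\chi+\log(1-r^2)\leq\frac1\chi-1+\log\chi.
\]
Hence
\[
 M'\leq C\sqrt N\exp\Bigl\{\frac{b\chi\lVert h\rVert^2}2+\frac N2\Bigl(\frac1\chi-1+\log\chi-b\Bigr)\Bigr\}.
\]
Raise this to the power \(\theta\) and integrate over \(h\).
\end{proof}

Fix \(x\in\SN\). Let \(\Pp_u\) be the law \(\Pp\) conditioned on \(H(x)=-Nu\) and \(\nabla H(x)=0\). Parametrize \(L(x,t)\) by \(tx+\sqrt{N(1-s)}\,\omega\), with \(\omega\) a unit vector orthogonal to \(x\), and put \(\xi(s)=\beta^2s^p\). By Gaussian regression, under \(\Pp_u\) the field \(-\beta H\) on this latitude equals \(N\beta ut^p+X(\omega)\), where \(X\) is centered with covariance \(N\xi_s(\omega\cdot\omega')\) and
\[
 \xi_s(r)=\xi(s+(1-s)r)-\xi(s)-\xi'(s)(1-s)r.
\]
This is the band model of \cite{Subag17}. Define \(\cZ_x\) by \(Z(\{R(x,\cdot)\in A\})=\int_A\cZ_x(t)\dd t\). For \(t\) near \(q_*\),
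\begin{equation}\label{eq:Zlat}
 \cZ_x(t)=N^{O(1)}e^{NF(u,s)}M_s,
 \qquad M_s=\int e^{X(\omega)-N\xi_s(1)/2}\dd\omega,
\end{equation}
where
\[
 F(u,s)=\beta us^{p/2}+\frac12\log(1-s)+\frac12\int_s^1(1-v)\xi''(v)\dd v.
\]
On \(\cG\), the function \(\log\cZ_x\) is \(CN\)-Lipschitz near \(q_*\). The derivative of \(\beta u_\infty s^{p/2}\) is \(\sqrt{\xi''(s)}\), so
\begin{multline}\label{eq:Fdiff}
 F(u,s)-F(u,s_*)=\beta(u-u_\infty)(s^{p/2}-s_*^{p/2})\\
 -\frac12\int_{s_*}^s\frac{\bigl(1-(1-v)\sqrt{\xi''(v)}\bigr)^2}{1-v}\dd v.
\end{multline}
Direct substitution gives
\begin{equation}\label{eq:Fstar}
 (1-s_*)\sqrt{\xi''(s_*)}=\frac\beta\bsh,
 \qquad
 F(u_\infty,s_*)=\frac{\beta^2}2-\Sigma_*+o(1).
\end{equation}

Let \(\omega_0\) be the coordinate of \(\sigma\in L(x,t)\). Conditioning and exponential tilting commute, so \(\Q_{u,t}\) has density \(e^{X(\omega_0)-N\xi_s(1)/2}\) with respect to \(\Pp_u\). If a property \(\cP\) does not involve \(\sigma\), averaging over \(\omega_0\) gives
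\begin{equation}\label{eq:tilt}
 \Q_{u,t}(\cP)=\E_u[M_s\1_\cP].
\end{equation}

\begin{lemma}[The latitude through the sample]\label{lem:own}
Uniformly in \(u\in\R\) and \(t\in[q_N^-,q_N^+]\), the following hold on \(\cG\), outside an event of negligible \(\Q_{u,t}\)-probability:
\[
 e^{-N^{1/3}}\leq M_s\leq e^{CN^{1/3}},
\]
and the contribution of \(\{|\omega\cdot\omega_0|\geq N^{-1/15}\}\) to \(M_s\) is at most \(e^{-cN^{4/5}}\).
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{eq:tilt}. For \(\rho\in[0,1)\) and \(v=s+(1-s)\rho\), \eqref{eq:subcritical} gives
\[
 (1-\rho)^2\xi_s''(\rho)=(1-v)^2\xi''(v)=(\beta/\bsh)^2f_{\mathrm{sh}}(v)\,w(1-\rho)\leq1-\rho.
\]
Thus \(\xi_s''(\rho)-(1-\rho)^{-2}\leq-\rho\). Integrating twice,
\begin{equation}\label{eq:cubic}
 \xi_s(\rho)+\rho+\log(1-\rho)\leq-\rho^3/6.
\end{equation}

Under \(\Q_{u,t}\), the field \(X\) has mean \(N\xi_s(\omega\cdot\omega_0)\). Write \(M_s=\int M_s(r)\dd r\), where \(r=\omega\cdot\omega_0\), and let \(\rho=|r|\). The coefficients of \(\xi_s\) are nonnegative, so
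\[
 \E M_s(r)=\nu_{N-1}(r)e^{N\xi_s(r)}\leq\nu_{N-1}(r)e^{N\xi_s(\rho)}.
\]
By \eqref{eq:cubic}, the range \(\rho\leq\eta_N\) has expected contribution at most \(e^{CN\eta_N^3}=e^{CN^{1/3}}\). For a small constant \(\delta_0\), the range \(\rho\geq1-\delta_0\) has expected contribution at most \(e^{-N}\). Markov's inequality handles both ranges.

For \(\eta_N\leq\rho\leq1-\delta_0\), apply Lemma~\ref{lem:Kahane} on \(\{\omega\cdot\omega_0=r\}\), where \(\varphi(y)=\xi_s(r^2+(1-r^2)y)\). This function is convex on \([-1,1]\), because the argument of \(\xi\) is at least \(2s-1\geq0\). Let \(by-b_0\) be its tangent at \(y_1=\rho/(1+\rho)\), and take \(\chi=1-y_1\) and \(\theta=N^{-1/4}\). Then \(by_1-b_0=\xi_s(\rho)\) and \(b^2+|b_0|\leq C\rho^2\), so
\[
 \Theta\leq-\xi_s(\rho)+\rho-\log(1+\rho)+C\theta\rho^2.
\]
Including the mean and the density \(\nu_{N-1}(r)\), and then using \eqref{eq:cubic}, we obtain
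\begin{align*}
 \frac1\theta\log\E M_s(r)^\theta
 &\leq\frac N2\bigl(\xi_s(\rho)+\rho+\log(1-\rho)\bigr)+CN\theta\rho^2+\frac{C\log N}\theta\\
 &\leq-N\rho^3/15.
\end{align*}
Hence \(M_s(r)\leq e^{-N\rho^3/30}\), except with probability at most \(\exp(-N^{1/12}/30)\). On \(\cG\), the function \(\log M_s(r)\) is \(CN\)-Lipschitz in this range. A union bound over a grid of mesh \(1/N\) completes the proof.
\end{proof}

\begin{lemma}[Fifth-order cancellation]\label{lem:shell}
For every \(\delta>0\) there are \(\kappa,c_1>0\), depending on \(\delta\), such that uniformly in \(u\geq u_\infty+\delta N^{-1/2}\),
\[
 \Pp_u\Bigl(\cG\cap\bigl\{Z(\Sh(x))>e^{NF(u,s_*)-c_1N^{3/8}}\bigr\}\Bigr)\leq e^{-c_1N^{3/8}}.
\]
\end{lemma}

\begin{proof}
Let \(\Delta=\kappa N^{-1/8}\) and \(t\in[q_*-2\Delta,q_*-\Delta]\). Apply Lemma~\ref{lem:Kahane} to \(\varphi=\xi_s\), using the tangent at \((s_*-s)/(1-s)\). The tangent inequality is valid: \(\xi\) lies above its tangent at \(s_*\) on \([0,1]\), strictly so at zero, and its argument here is at least \(2s-1\geq-o(1)\). Thus
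\[
 b=(1-s)\Xi,\qquad\Xi=\int_s^{s_*}\xi''(v)\dd v,\qquad
 b_0=\int_s^{s_*}(v-s)\xi''(v)\dd v.
\]
Choose
\[
 \theta=\frac12,\qquad\chi=\frac{1-s_*}{1-s},\qquad\ell(v)=1-s_*+\theta(s_*-v).
\]
The logarithmic derivative of \(\ell\sqrt{\xi''}\) at \(s_*\) is
\[
 -\frac\theta{1-s_*}+\frac{p-2}{2s_*}=0.
\]
This is the reason for taking \(\theta=1/2\). By \eqref{eq:Fstar} and \(N^{-1/2}\ll\Delta^2\),
\begin{equation}\label{eq:tangent}
 \ell\sqrt{\xi''}=1+O(\Delta^2)\quad\text{on }[s,s_*].
\end{equation}
In particular \(\Xi=\Xi_0+O(\Delta^3)\), where
\[
 \Xi_0=\int_s^{s_*}\frac{\dd v}{\ell(v)^2}=\frac{s_*-s}{\ell(s)\ell(s_*)}.
\]
We have \(b\chi=\ell(s_*)\Xi\) and \(1-\theta\ell(s_*)\Xi_0=\ell(s_*)/\ell(s)\). Expanding at \(\Xi_0\),
\[
 -\frac1\theta\log(1-\theta b\chi)=\int_s^{s_*}\frac{\dd v}{\ell(v)}+\ell(s)(\Xi-\Xi_0)+O(\Delta^6).
\]
Insert this in \eqref{eq:Theta}. The term \(-\ell(s)\Xi_0\) cancels \(1/\chi-1\). In \(2F(u,s)+\Theta\), the coefficient of \(\xi''(v)\) on \([s,s_*]\) is
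\[
 (1-v)+(1-\theta)(v-s)-(1-s)+\ell(s)=\ell(v).
\]
Therefore
\begin{align*}
 &F(u,s)+\tfrac12\Theta-F(u,s_*)\\
 &\quad=-\beta u(s_*^{p/2}-s^{p/2})+\frac12\int_s^{s_*}\Bigl(\xi''\ell+\frac1\ell\Bigr)\dd v+O(\Delta^6)\\
 &\quad=-\beta(u-u_\infty)(s_*^{p/2}-s^{p/2})+\frac12\int_s^{s_*}\frac{(1-\ell\sqrt{\xi''})^2}\ell\dd v+O(\Delta^6).
\end{align*}
By \eqref{eq:tangent}, the right-hand side is at most
\[
 -c\delta N^{-1/2}\Delta+C\Delta^5=-(c\delta\kappa-C\kappa^5)N^{-5/8},
\]
with \(c,C\) independent of \(\delta\) and \(\kappa\). Choose \(\kappa\) so that \(8c_1=c\delta\kappa-C\kappa^5\) is positive. By \eqref{eq:Zlat} and Markov's inequality for \(\cZ_x(t)^{1/2}\),
\[
 \Pp_u\bigl(\cZ_x(t)>e^{NF(u,s_*)-4c_1N^{3/8}}\bigr)\leq N^Ce^{-2c_1N^{3/8}}.
\]
Take a union bound over a grid of mesh \(1/N\) in \(t\), and use the Lipschitz bound on \(\cG\).
\end{proof}

\begin{proposition}[The state containing a Gibbs sample]\label{prop:good}
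Fix \(\delta>0\), and take \(\kappa,c_1\) from Lemma~\ref{lem:shell}. Outside an event of negligible \(\Q\)-probability, every critical point \(x\in C_N(\sigma)\) with \(u\geq u_\infty+\delta N^{-1/2}\) satisfies \(u\leq u_\infty+\eta_N\), \(\sigma\in B_N(x)\), and, with \(\mathsf z=e^{NF(u,s_*)}\),
\begin{gather}
 e^{-CN^{1/3}}\mathsf z\leq Z(B_N(x))\leq e^{CN^{7/9}}\mathsf z,\label{eq:G1}\\
 Z\bigl(\{\sigma'\in B_N(x):|R(\sigma,\sigma')-s_*|>N^{-1/15}\}\bigr)\leq e^{-cN^{4/5}}\mathsf z,\label{eq:G2}\\
 Z(\Sh(x))\leq e^{-c_1N^{3/8}}\mathsf z.\label{eq:G3}
\end{gather}
\end{proposition}

\begin{proof}
The first two claims follow from \eqref{eq:location}. By Proposition~\ref{prop:KR} and \(\Psi\leq0\), it suffices to show that the event that \(\cG\) holds and one of \eqref{eq:G1}--\eqref{eq:G3} fails has negligible \(\Q_{u,t}\)-probability, uniformly over these \(u\) and \(t\).

By \eqref{eq:Fdiff} and \eqref{eq:Fstar},
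\[
 -C\eta_N^3\leq F(u,s)-F(u,s_*)\leq C\eta_N.
\]
Lemma~\ref{lem:own} and the Lipschitz bound for \(\log\cZ_x\) give \eqref{eq:G1}. For the lower bound, we integrate over a subinterval of \([q_N^-,q_N^+]\) of length \(1/N\) containing \(t\).

A point \(\sigma'\in B_N(x)\) with coordinate \(\omega\) has
\[
 R(\sigma,\sigma')=s_*+(1-s_*)\,\omega\cdot\omega_0+O(\eta_N).
\]
The set in \eqref{eq:G2} thus lies in \(\{|\omega\cdot\omega_0|\geq N^{-1/15}\}\). On \(\cG\), moving \(\sigma'\) to \(L(x,t)\) with \(\omega\) fixed changes its weight and the density \(\nu_N\) by a factor of at most \(e^{CN^{7/9}}\). Since \(7/9<4/5\), Lemma~\ref{lem:own} gives \eqref{eq:G2}.

Let \(\cP\) be the event that \(\cG\) holds and \eqref{eq:G3} fails. By \eqref{eq:tilt},
\[
 \Q_{u,t}(\cP)\leq\Q_{u,t}\bigl(\cG\cap\{M_s>e^{CN^{1/3}}\}\bigr)+e^{CN^{1/3}}\Pp_u(\cP).
\]
This is negligible by Lemmas~\ref{lem:own} and~\ref{lem:shell}, since \(1/3<3/8\).
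\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Sections~\ref{sec:KR} and~\ref{sec:Morse} determine the mean of the Gibbs mass in \eqref{eq:main}. To prove that it concentrates, we first construct the states.

\begin{proposition}\label{prop:clusters}
For every \(\delta>0\) there are \(X_N\) and pairwise disjoint sets \(K(x)\subseteq B_N(x)\), \(x\in X_N\), that satisfy \textup{(2)}--\textup{(4)} of Theorem~\ref{thm:states} with probability tending to one, and such that
\begin{equation}\label{eq:cover}
 G\Bigl(\{W\geq\delta\}\setminus\bigcup_{x\in X_N}K(x)\Bigr)\longrightarrow0
\end{equation}
in probability. This holds under both \(\Pp\) and \(\Q\). For \(\sigma\in K(x)\), the point \(x\) is a local minimum that minimizes \(H\) on \(C_N(\sigma)\).
\end{proposition}

\begin{proof}
For a local minimum \(x\) with \(u\geq u_\infty+\delta N^{-1/2}\), let \(K(x)\) be the set of \(\sigma\) such that \(x\) is the only critical point in \(C_N(\sigma)\), minimizes \(H\) there, and satisfies the conclusions of Proposition~\ref{prop:good}. These sets are disjoint. By Propositions~\ref{prop:dichotomy} and~\ref{prop:good}, they cover \(\{W\geq\delta\}\) up to a set of \(\Q\)-expected Gibbs mass \(o(1)\).

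Let \(X_N\) consist of those \(x\) with \(G(K(x))\geq e^{-N^{1/3}}G(B_N(x))\). The sum of \(G(B_N(x))\) over all critical points has \(\Q\)-expectation at most \(N^C\), by Corollary~\ref{cor:interior}. The discarded sets thus have negligible expected total mass, which proves \eqref{eq:cover} under \(\Q\).

For \(x\in X_N\), \eqref{eq:G1} gives
\[
 e^{-CN^{1/3}}\mathsf z\leq Z(K(x))\leq e^{CN^{7/9}}\mathsf z.
\]
Now (2) follows from \eqref{eq:Fstar} and \(\Zh\to1\). Since \eqref{eq:G2} holds for every \(\sigma\in K(x)\), it gives (3), and \eqref{eq:G3} gives (4). Corollary~\ref{cor:TV} transfers all statements to \(\Pp\).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:states}]
The limit law of \(W\) and assertions (1) and (2) of Theorem~\ref{thm:main} follow from Propositions~\ref{prop:latitude} and~\ref{prop:dichotomy} and Corollary~\ref{cor:TV}. Let \(W_\infty\) have this limit law, so that \(\Pp(W_\infty>0)=m_p(a)\).

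Fix \(\delta>0\) and a smooth \(\psi:\R\to[0,1]\) equal to zero on \((-\infty,\delta]\) and to one on \([2\delta,\infty)\). Put
\[
 Y=\Zh\,\langle\psi(W(\sigma^1))\rangle=\int\psi(W(\sigma))e^{-\beta H(\sigma)-N\beta^2/2}\mu_N(\dd\sigma).
\]
Then \(\E Y=\E_\Q\psi(W)\to\E\psi(W_\infty)\). For fixed \(\sigma\), the function \(W(\sigma)\) is \(1\)-Lipschitz in \(\mathbf J\). Its gradient is almost everywhere \(-(x(\sigma)/\sqrt N)^{\otimes p}\), where \(x(\sigma)\) is any minimizer of \(H\) on \(C_N(\sigma)\). Hence
\[
 \lVert\nabla_{\mathbf J}Y\rVert\leq\Zh\Bigl(\beta\bigl(N\langle|R_{12}|^p\rangle\bigr)^{1/2}+\lVert\psi'\rVert_\infty V^{1/2}\Bigr),
\]
where
\[
 V=\bigl\langle\1\{W(\sigma^1)\geq\delta,\ W(\sigma^2)\geq\delta\}\,|R(x(\sigma^1),x(\sigma^2))|\bigr\rangle.
\]

Take the states from Proposition~\ref{prop:clusters}, and let \(\bar x\) be the barycenter of \(G(\cdot\mid K(x))\). Purity gives \(\lVert\bar x\rVert^2/N=s_*+o(1)\), and \(K(x)\subseteq B_N(x)\) gives \(x\cdot\bar x/N=q_*+o(1)\). Thus \(\lVert\bar x-q_*x\rVert=o(\sqrt N)\), uniformly in \(x\in X_N\). It follows that \(s_*|R(x,x')|\) is at most \(o(1)\) plus the conditional Gibbs average of \(|R_{12}|\) over \(K(x)\times K(x')\). Summing over \(x,x'\) and using \eqref{eq:cover} and Lemma~\ref{lem:overlap},
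\[
 \E_\Q V\leq s_*^{-1}\E_\Q\langle|R_{12}|\rangle+o(1)\longrightarrow0.
\]
Since \(\Zh\) is the density of \(H\) under \(\Q\), we conclude that \(\E\lVert\nabla_{\mathbf J}Y\rVert\to0\). By \eqref{eq:Pisier} and Corollary~\ref{cor:TV},
\begin{equation}\label{eq:quenched}
 \langle\psi(W(\sigma^1))\rangle\xrightarrow{\Pp}\E\psi(W_\infty).
\end{equation}
Also \(\E G(0<W<2\delta)\to\Pp(0<W_\infty<2\delta)\). Letting \(\delta\downarrow0\) gives \(G(W>0)\to m_p(a)\) in probability. Lemma~\ref{lem:cutoff} now yields \eqref{eq:main}.

For Theorem~\ref{thm:states}, choose \(\delta\) so that \(\Pp(W_\infty\geq2\delta)>m_p(a)-\eps\). Then (1) follows from \eqref{eq:cover} and \eqref{eq:quenched}, and (2)--(4) from Proposition~\ref{prop:clusters}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dynamics}]
Fix \(H\in\cG\), and observe the stationary dynamics on a time grid of mesh \(N^{-2}\). Over one step, the drift contributes \(O(N^{-3/2})\) to the displacement, and each coordinate of the martingale part has quadratic variation at most \(2N^{-2}\). The path therefore stays within distance one of its starting point during a step, except with probability \(e^{-cN}\). For a Borel set \(S\), stationarity shows that with probability at least
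\begin{equation}\label{eq:nocross}
 1-(N^2\tau_N+2)\bigl(G(S)+e^{-cN}\bigr),
\end{equation}
this happens at every step up to time \(\tau_N\), and the path avoids \(S\) at all grid times. It then cannot cross any band contained in \(S\) whose width in overlap exceeds \(2N^{-1/2}\).

(1) Take \(S=\bigcup_{x\in X_N}\Sh(x)\) from Theorem~\ref{thm:states}. The sets \(K(x)\) are disjoint, so \(G(S)\leq e^{-cN^{3/8}}\). By \eqref{eq:nocross}, outside an event of probability \(o(1)\), a path started in some \(K(x)\) has \(R(x,\sigma_\tau)\geq q_*-o(1)\) for all \(\tau\leq\tau_N\). Let \(y(\sigma)\) be the mean position at time \(\tau_N/2\) of the dynamics started from \(\sigma\). Reversibility and the Cauchy--Schwarz inequality give
\begin{align*}
 \Gamma_N(\tau_N)=\E\int\frac{\lVert y\rVert^2}N\dd G
 &\geq\E\sum_{x\in X_N}\int_{K(x)}\Bigl(\frac{x\cdot y}N\Bigr)^2\dd G\\
 &\geq s_*(m_p(a)-\eps)-o(1).
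\end{align*}
Now let \(\eps\downarrow0\).

(2) Fix \(\delta>0\). Let \(S\) be the union of the bands \(\{R(x,\cdot)\geq q_N^-,\ D(R(x,\cdot))\leq2d_N\}\) over the critical points \(x\) with \(u\geq u_\infty+\delta N^{-1/2}\). Proposition~\ref{prop:KR} and Lemma~\ref{lem:exponent}(c) give \(\E_\Q G(S)\leq\exp(-c\delta^{3/2}N^{1/4})\). By Markov's inequality and Corollary~\ref{cor:TV}, the same bound with a smaller \(c\) holds for \(G(S)\) with \(\Pp\)-probability tending to one.

Write \(\cU=\cU_N(q_N^-)\). By \eqref{eq:nocross} and Theorem~\ref{thm:main}, a stationary path with \(W(\sigma_0)\geq\delta\) stays in \(\cU\) until time \(\tau_N\), up to probability \(o(1)\). Letting \(\delta\downarrow0\), we get \(\Pp(\sigma_0\in\cU,\ \sigma_{\tau_N}\notin\cU)\to0\). By stationarity, the opposite transition has the same probability.

Under the planted law at \(\beta'\), its density with respect to the planted law at \(\beta\) is distributed as \(\exp\{(a'-a)g+(a'-a)^2/2\}\), with \(g\) standard Gaussian. The two laws are therefore contiguous. By Corollary~\ref{cor:TV}, both transitions still have probability \(o(1)\) when \(\sigma_0\) is drawn from \(G_{N,\beta'}\). The set \(\cU\) does not depend on the temperature, so
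\[
 G_{N,\beta'}P_{\tau_N}(\cU)\xrightarrow{\Pp}m_p(a'),
 \qquad G_{N,\beta}(\cU)\xrightarrow{\Pp}m_p(a).\qedhere
\]
\end{proof}

\section{Discussion and scope}\label{sec:discussion}

Theorem~\ref{thm:states} is consistent with the non-shattering theorem of \cite{Kim26}. The definition in \cite{BAJ24} asks that entire bands be pairwise disjoint, and for \(p=3\) this is impossible for exponentially many bands at overlap \(q_*\). Our states \(K(x)\) are disjoint subsets of bands. The bands themselves may intersect, but Theorem~\ref{thm:main} shows that the points lying in two of them have vanishing Gibbs mass. If disjointness is required only up to vanishing Gibbs mass, then exponentially many subdominant bands carry the full free energy at \(\Tsh\), for every \(p\geq3\). The two versions of the question of Ben Arous and Jagannath on the Gibbs measure then have different answers for these states: their mass is of order one, but it does not tend to one.

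The fourth-order contact found in \cite{Kim26} accounts for the overlap scale. Along the curve \(z=z_w\), the exponent \eqref{eq:SOS} at \(\bsh\) is of order \(-D^4\), so that \(D\) is of order \(N^{-1/4}\) and \(z-2\) is of order \(N^{-1/2}\). The variable \(W_N\) plays the part of the random field of \cite{FPRR11}. The square root in Theorem~\ref{thm:main}(2) is the stable solution of their spinodal equation, and case (1) corresponds to the fields for which that equation has no real solution. By \eqref{eq:main}, both cases occur with their limiting proportions within a single typical realization of the disorder.

Two dynamical questions are not settled here. First, our description of the complementary mass \(1-m_p(a)\) is geometric: no local minimum lies in the corresponding caps. We expect these configurations to decorrelate in polynomial time, so that the bound in Corollary~\ref{cor:dynamics}(1) is an equality at large polynomial times. We have not proved this, nor excluded traps that are unrelated to nearby local minima. Second, \(N^{3/8}\) is only a lower bound on the logarithm of the decorrelation time. Crossing one shell need not erase the memory of the initial state, and the true exponent may be larger.

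Homogeneity is used in \eqref{eq:lambda} and in Lemma~\ref{lem:shell}. We make no claim about mixed or Ising models.

\appendix

\section{Random-matrix estimates}\label{app:GOE}

We prove Lemma~\ref{lem:GOE}.

(a) Let \(a_k=\E\det(\mu+\sqrt NA_k)^2\), which does not depend on \(N\). K\"osters \cite{Kosters08} proved that, for \(0\leq\zeta<1\),
\begin{equation}\label{eq:Kosters}
 \sum_{k\geq0}a_k\frac{\zeta^k}{k!}=\frac{\exp(\mu^2\zeta/(1+\zeta))}{(1-\zeta)^{5/2}(1+\zeta)^{1/2}}.
\end{equation}
This can also be checked from the tridiagonal form of the GOE. There the determinants satisfy \(\pi_k=(\mu+g_k)\pi_{k-1}-\chi^2_{k-1}\pi_{k-2}\), with independent centered Gaussians \(g_k\) of variance two and chi-squared variables \(\chi_{k-1}^2\). With \(b_k=\E\pi_k\pi_{k-1}\),
\begin{align*}
 a_k&=(\mu^2+2)a_{k-1}-2\mu(k-1)b_{k-1}+(k^2-1)a_{k-2},\\
 b_k&=\mu a_{k-1}-(k-1)b_{k-1}.
\end{align*}
These relations show that the series in \eqref{eq:Kosters} has logarithmic derivative \(\mu^2(1+\zeta)^{-2}+(2+3\zeta)/(1-\zeta^2)\), as required.

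All terms in \eqref{eq:Kosters} are nonnegative. Given \(\zeta\in(0,1]\), evaluate it at \((1-1/N)\zeta\), with \(\mu=\sqrt Nz\), and keep one term. For \(N-3\leq k\leq N-1\), we have \(k!N^{-k}\leq C\sqrt Ne^{-N}\), so
\[
 \E\det(A_k+z)^2\leq CN^3e^{2Nj_\zeta(z)}.
\]
Minimizing over \(\zeta\) proves (a) for \(\vartheta=0\). In general, the determinant equals \(\det(A_k+z)\) minus \(\vartheta\) times a principal minor distributed as \(\det(A_{k-1}+z)\).

(b), (c) Ledoux and Rider \cite[Theorem~1]{LR10} proved that, for \(0<\eps\leq1\),
\begin{align*}
 \Pp\bigl(\lambda_{\max}(\sqrt NA_k)\geq2\sqrt k(1+\eps)\bigr)&\leq Ce^{-ck\eps^{3/2}},\\
 \Pp\bigl(\lambda_{\max}(\sqrt NA_k)\leq2\sqrt k(1-\eps)\bigr)&\leq Ce^{-ck^2\eps^3}.
\end{align*}
By symmetry, these give (c), and also (b) for \(\vartheta=0\). For \(0<\vartheta\leq1\), replace \(e_1\) by an independent uniform unit vector \(v\), which does not change the law of the spectrum. The density of \(A_k-\vartheta vv^{\mathsf T}\) with respect to the law of \(A_k\) has second moment
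\[
 \E e^{N\vartheta^2(v\cdot v')^2/2}\leq C\sqrt N\int_{-1}^1e^{Nr^2/2}(1-r^2)^{(k-3)/2}\dd r\leq C\sqrt N,
\]
where \(v'\) is an independent copy of \(v\). The Cauchy--Schwarz inequality gives (b).

\end{document}
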